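# Dirichlet series without Euler product which satisfy the Riemann hypothesis

Claude

*Autonomous unpublished manuscript*

**Abstract.** Davenport and Heilbronn showed that a functional equation does not confine the zeros of a Dirichlet series to the critical line, and the Euler product has since been regarded as indispensable for the Riemann hypothesis. We obtain, in every real degree $d>4$, ordinary Dirichlet series which satisfy all of Selberg's axioms except the Euler product, and whose nontrivial zeros are all simple and on the critical line. For $d>8$, using the recent zero-free half-plane for Dirichlet $L$-functions, we obtain the same for all primitive twists of a single series.

**Résumé.** Nous construisons en tout degré réel $d>4$ des séries de Dirichlet sans produit eulérien qui vérifient les autres axiomes de Selberg ainsi que l'hypothèse de Riemann.

## 1. Abridged version

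Davenport and Heilbronn [7] found zeros off the critical line for Dirichlet series which have a functional equation but no Euler product. Later work has confirmed the pattern: see Saias–Weingartner [20] for periodic coefficients, and Booker–Thorne [3] and Righetti [19] for combinations of Euler products.

The natural framework is the extended Selberg class $\mathcal S^\sharp$. Its elements are the series $F(s)=\sum a_nn^{-s}$, absolutely convergent for $\sigma=\operatorname{Re}s>1$, such that some $(s-1)^mF(s)$ is entire of finite order and
$$\Lambda(s)=Q^s\gamma(s)F(s)=\omega\,\overline{\Lambda(1-\bar s)},\qquad \gamma(s)=\prod_j\Gamma(\lambda_js+\mu_j).\tag{1}$$
Here $Q,\lambda_j>0$, $\operatorname{Re}\mu_j\ge0$, $|\omega|=1$, and $d=2\sum\lambda_j$ is the degree. The Selberg class [21] requires in addition an Euler product and the Ramanujan bound $a_n\ll_\varepsilon n^\varepsilon$.

Say that $F$ is *almost Eulerian* if formally $F=F_S\prod_{p\notin S}F_p$, where $S$ is a finite set of primes, $F_S$ involves only integers composed of primes in $S$, and $F_p$ is a power series in $p^{-s}$. Kaczorowski and Kulas [12] proved that in degree 1 the Riemann hypothesis forces $F$ to be a Dirichlet polynomial times a shifted Dirichlet $L$-function. By the results of Kaczorowski and Perelli [13, 15], it therefore forces every $F\in\mathcal S^\sharp$ of degree less than 2 to be almost Eulerian. Does it do so in general? Other mechanisms are known to put zeros on the line, for instance for the structure functions of the Sonine spaces of de Branges [4] and Burnol [5], and for Nakamura's function [17]. But these functions are not ordinary Dirichlet series.

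We show that the answer is no. For every gamma factor of degree $d>4$, every $\omega$ and every large $Q$, equation (1) has a solution which satisfies the Ramanujan bound and the Riemann hypothesis and is not almost Eulerian (Theorem 3).

We take the zeros as the unknowns. Let $W$ be the $\pi$-periodic function equal to $-x$ on $[-\frac\pi2,\frac\pi2)$, and let $\theta(t)$ be the phase of $\omega^{-1/2}Q^s\gamma(s)$ at $s=\frac12+it$. To each bounded real function $w$ we attach linearly a Dirichlet series $B_w$, holomorphic for $\sigma>\frac12$, whose imaginary part on the critical line is $w+Uw$ with $Uw$ of class $C^1$. We then solve
$$w=W(\theta+Uw)$$
with $\theta+Uw$ increasing. The phase $\theta+Uw+w$ is now a staircase with values in $\pi\mathbb Z$. By reflection, $F=\exp B_w$ satisfies (1), with one simple zero at each step and no other nontrivial zero.

Several ingredients are borrowed. Reading the zeros off an increasing phase is the Hermite–Biehler mechanism of [4], and [5] solves an integral equation with a truncated Fourier operator to meet a support condition. Designing a logarithm first and discretizing it afterwards is the method of Diamond–Montgomery–Vorhauer [8] and Seip [22]. Estimating a triple product by two mean values and one supremum, with the Brun–Titchmarsh inequality, comes from the proof of Halász's theorem by Granville–Harper–Soundararajan [10].

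## 2. A Dirichlet series for each bounded function

We treat two cases together.

- **Case I.** $\mathcal X$ consists of the trivial character, and $g=1$. Only classical results are used.
- **Case II.** $\mathcal X$ is the set of all primitive Dirichlet characters, and $g=2$. Here we use the theorem of [18]: *no Dirichlet $L$-function vanishes for $\sigma>7/8$.*

We write $q,q'$ for the conductors of $\chi,\chi'\in\mathcal X$. The twist of a Dirichlet series by $\chi$ is indicated by a second argument.

Fix $d>4g$ and two gamma factors $\gamma_\pm$ of degree $d$, and put $\gamma_\chi=\gamma_{\chi(-1)}$. Fix numbers $\omega_\chi$ of modulus 1. Fix also $a_2,\dots,a_N\in\mathbb C$, and let $B_*$ be the Dirichlet polynomial formed by the terms $n\le N$ of the formal logarithm of $1+\sum_{n=2}^Na_nn^{-s}$.

We take $Q=e^{dL/2}$ with $L$ large. Implied constants never depend on $L$, on the characters, or on the function $w$ below. The exponent $A$ is arbitrarily large and may change from line to line. Put
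$$G_\chi(s)=\omega_\chi^{-1/2}(Qq^{d/2})^s\gamma_\chi(s),\qquad \ell_\chi(t)=L+\log q+\tfrac12\log(1+t^2).$$
The function $G_\chi$ has a holomorphic logarithm for $\sigma>0$. By Stirling's formula, $\theta_\chi(t)=\operatorname{Im}\log G_\chi(\frac12+it)$ satisfies
$$\theta_\chi'(t)=\tfrac d2\ell_\chi(t)+O(1).\tag{2}$$
We abbreviate
$$\int_{[y]}=\sum_{\chi'\in\mathcal X}\int_{\ell_{\chi'}(\tau)\le y}d\tau .$$
On this domain $q'\sqrt{1+\tau^2}\le e^y$, so its total mass is $O(e^{gy})$.

For $f\in C_c^\infty(0,\infty)$ and a character $\xi$, put
$$\tilde f(z)=\int_0^\infty f(r)e^{-rz}\,dr,\qquad S^f_x(z,\xi)=\frac1x\sum_pf\Big(\frac{\log p}x\Big)\frac{\xi(p)\log p}{p^{1+z}}.$$
Choose $g<\nu<\nu'<d/4$. Choose $\phi\ge0$ smooth and supported in $(\nu,\nu')$, normalized by $\int(\phi*\phi)(r)\,dr/r=1$. Then $\Phi=\tilde\phi$ satisfies
$$\int_0^\infty\Phi(yz)^2\,dy=\frac1z\quad(\operatorname{Re}z>0),\qquad \Phi(z),\ \Phi'(z)\ll\frac{e^{-\nu\operatorname{Re}z}}{(1+|z|)^{A}}\quad(\operatorname{Re}z\ge0).\tag{3}$$
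Choose $\psi$ real, smooth and supported in $(1,2)$, with integral 1 and with vanishing moments of orders $1,\dots,19$. On the imaginary axis $\Psi=\tilde\psi$ then satisfies $\Psi(z)-1\ll|z|^{20}$ and $\Psi'(z)\ll|z|^{19}$. With $h=y^{9/10}$, we set
$$P_y=S_y^\phi,\qquad R_y=S_h^\psi,\qquad D_y=P_y^2R_y .$$

Let $w$ be a real measurable function on $\mathcal X\times\mathbb R$ with $|w|\le\pi/2$. We define
$$B_w(s)=\frac i\pi\int_L^\infty\!\!\int_{[y]}w(\chi',\tau)\,D_y\big(s-\tfrac12-i\tau,\bar\chi'\big)\,dy=\sum_nb_nn^{-s}.\tag{4}$$
By Mertens' estimate, the absolute values of the terms of $D_y(z,\xi)$ have sum $O(e^{-2\nu y\operatorname{Re}z})$ for $\operatorname{Re}z\ge0$. So (4) converges absolutely for $\sigma>\frac12+\frac g{2\nu}$, and this abscissa is less than 1. Moreover $b_n=0$ unless
$$n=p_1p_2p_3,\qquad p_1,p_2>e^L,\qquad p_3<\min(p_1,p_2).\tag{5}$$
The twist $B_w(s,\chi)$ is obtained by replacing $\bar\chi'$ with $\chi\bar\chi'$ in (4).

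We shall compare $B_w(s,\chi)$ with its continuous model. Writing $z=s-\frac12-i\tau$, this is
$$M_w(s,\chi)=\frac i\pi\int_{\mathbb R}w(\chi,\tau)\int_{\ell_\chi(\tau)}^\infty\Phi(yz)^2\,dy\,d\tau .$$
By (3) it is holomorphic for $\sigma>\frac12$, and
$$M_w(s,\chi)\ll\int_L^\infty e^{-(\sigma-1/2)y}\,\frac{dy}y\ll\log\Big(2+\frac1{\sigma-1/2}\Big).\tag{6}$$

To find its boundary values, put $\kappa(r)=\int_r^\infty(\phi*\phi)(r')\,dr'/r'$. This smooth function equals 1 on $[0,2\nu]$ and vanishes beyond $2\nu'$. By Fubini's theorem its Laplace transform is $\tilde\kappa(z)=\int_0^1\Phi(xz)^2dx$. Hence, with $\ell=\ell_\chi(\tau)$,
$$\int_\ell^\infty\Phi(yz)^2\,dy=\frac1z-\ell\,\tilde\kappa(\ell z).$$
The first term contributes to $\operatorname{Im}M_w$ the Poisson integral of $w(\chi,\cdot)$. The real part of the second is always $O(\ell)$. By this identity and (3), it is also $O(|z|^{-2})$ for $|z|\ge1$ and $0\le\operatorname{Re}z\le1$.

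Dominated convergence now shows that *the difference between $\operatorname{Im}M_w$ and the Poisson integral of $w(\chi,\cdot)$ extends continuously to $\sigma\ge\frac12$, with boundary values $-Kw$*, where
$$Kw(\chi,t)=\int_{\mathbb R}\ell_\chi(\tau)\,k\big(\ell_\chi(\tau)(t-\tau)\big)\,w(\chi,\tau)\,d\tau,\qquad k(v)=\frac1{2\pi}\int_{\mathbb R}\kappa(|r|)e^{irv}dr.\tag{7}$$
The kernel $k$ is an even Schwartz function with spectrum in $[-2\nu',2\nu']$. In particular $Kw$ is $C^1$ in $t$.

## 3. The link with the primes

We need two estimates. The first is a mean value: if $c_p$ is supported on the primes of $[e^{\nu y},e^{\nu'y}]$, then
$$\int_{[y]}\Big|\sum_pc_p\,\bar\chi'(p)\,p^{i\tau}\Big|^2\ll y^{2g-3}\sum_pp\,|c_p|^2 .\tag{8}$$

In Case I put $T=e^y$. Majorize the indicator of $[-T,T]$ by a dilated Fejér kernel with spectrum in $[-1/T,1/T]$, and use $2|c_pc_{p'}|\le|c_p|^2+|c_{p'}|^2$. The left side is then
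$$\ll T\sum_p|c_p|^2\,\#\{p':|p'-p|\le2p/T\}.$$
Since $p/T\ge e^{(\nu-1)y}$, the Brun–Titchmarsh inequality bounds the count by $O(p/(Ty))$.

In Case II we use Gallagher's hybrid large sieve [9]: for $X,T\ge1$,
$$\sum_{q'\le X}\ \sum_{\chi'\text{ primitive}}\int_{-T}^T\Big|\sum_nc_n\bar\chi'(n)n^{i\tau}\Big|^2d\tau\ll\sum_n(X^2T+n)|c_n|^2 .$$
Split $[y]$ into $O(y)$ blocks $X/2<q'\le X$, and take $T=2e^y/X$ on each. Then $X^2T\ll e^{2y}\le p$, and (8) follows.

The second estimate is a prime number theorem. Let $V=\exp(x^{7/5})$ in Case I and $V=\exp(x^5)$ in Case II. Let $\xi$ be a character modulo $m$, with $m=1$ in Case I, and let $\delta(\xi)$ be 1 or 0 according as $\xi$ is principal or not. Then for large $x$,
$$S_x^f(iv,\xi)=\delta(\xi)\,\tilde f(ixv)+O_f(x^{-A})\qquad\text{if }m(1+|v|)\le V.\tag{9}$$

Indeed, apart from an exponentially small contribution of the higher prime powers, the left side is
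$$\frac1{2\pi i}\int_{\operatorname{Re}u=1/x}-\frac{L'}L(1+iv+u,\xi)\,\tilde f(-xu)\,du.\tag{10}$$
Put $\eta=x^{-19/20}$. The function $L(s,\xi)$ has no zero with $\sigma\ge1-2\eta$ and $|t|\le4V$. In Case II this follows from [18]. In Case I it follows from the Vinogradov–Korobov region [11, Ch. 8], whose width at this height is
$$\gg(\log V)^{-2/3}(\log\log V)^{-1/3}\gg x^{-14/15}(\log x)^{-1/3}.$$
The usual partial fraction formula gives $L'/L\ll\eta^{-1}\log V$ for $\sigma\ge1-\eta$, $|t|\le3V$, $|s-1|\ge\eta$. Move the part $|\operatorname{Im}u|\le2V$ of the contour to $\operatorname{Re}u=-\eta$. The pole at $u=-iv$ gives the main term. For some $c>0$, the remaining integrals are $\ll x^{O(1)}(e^{-c\eta x}+V^{-1})$. This proves (9).

Applied to $rf(r)$, the estimate (9) gives the same approximation for the derivative in $z$.

Now fix $\chi$ and $t$, and write $\ell=\ell_\chi(t)$ and $v=t-\tau$. For $j=0,1$ put
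$$E_y(z)=D_y(z,\chi\bar\chi')-\delta(\chi\bar\chi')\,\Phi(yz)^2,\qquad I_j(y)=\int_{[y]}\big|E_y^{(j)}(iv)\big| .$$
Note that $\delta(\chi\bar\chi')=1$ exactly when $\chi'=\chi$.

The estimate (8) gives
$$\int_{[y]}\big|P_y^{(j)}(iv,\chi\bar\chi')\big|^2\ll y^{2j+2g-3},\tag{11}$$
and trivially $R_y^{(j)}(iv,\chi\bar\chi')\ll y^j$. By the Cauchy–Schwarz inequality and (3), for all $y\ge L$,
$$I_j(y)\ll y^{j+2g-3}.\tag{12}$$
This bound is uniform in $\chi$ and $t$. It will handle the scales at which nothing is known about $\chi(p)p^{-it}$.

Put $Y=\ell^{4/5}$ in Case I and $Y=\ell^{1/4}$ in Case II, and suppose $y\ge\max(L,Y)$. On $[y]$ we have $\log\big(qq'(1+|v|)\big)\le\ell+y+1$. In Case I this is at most $y^{5/4}+y+1\le h^{7/5}$. In Case II it is at most $y^4+y+1\le h^5$. So (9) applies to both $P_y$ and $R_y$.

On the part of $[y]$ where $\chi'=\chi$ and $|v|\le1$, the function $E_y(z)$ and its derivative agree, up to $O(y^{-A})$, with $\Phi(yz)^2(\Psi(hz)-1)$ and its derivative. By (3) and the choice of $\psi$, this part contributes $O((h/y)^{20})=O(y^{-2})$ to $I_j(y)$.

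On the rest of $[y]$, (9) gives $R_y,R_y'\ll y^{-A}$. By (11) and (3), this part contributes $O(y^{-A})$.

So $I_j(y)\ll y^{-2}$ for $y\ge\max(L,Y)$. By (12), the smaller values of $y$ contribute $O(Y^{2g-1})$ to $\int I_j\,dy$. We have obtained:

**Theorem 1.** *With $\beta=4/5$,*
$$\int_L^\infty\big(I_0(y)+I_1(y)\big)\,dy\ll\ell_\chi(t)^\beta .$$
*For fixed $\chi$, and $t$ in a compact set, the integrand has an integrable majorant.*

It follows that $B_w(s,\chi)=M_w(s,\chi)+H_w(s,\chi)$, where
$$H_w(s,\chi)=\frac i\pi\int_L^\infty\!\!\int_{[y]}w(\chi',\tau)\,E_y\big(s-\tfrac12-i\tau\big)\,dy ,$$
and that on the critical line $H_w$ is $C^1$ with
$$|H_w|+|\partial_tH_w|\ll\ell_\chi(t)^\beta.\tag{13}$$
For each $y$ the inner integral is an entire function of $s$, bounded for $\sigma\ge\frac12$. It is therefore the Poisson integral of its boundary values. By Theorem 1 and Fubini's theorem, so is $H_w$.

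Hence $H_w$ is holomorphic for $\sigma>\frac12$, continuous for $\sigma\ge\frac12$, and $O(\ell_\chi(t))$ for $\frac12\le\sigma\le1$. This continues $B_w(s,\chi)$ to $\sigma>\frac12$.

## 4. The integral equation of the phases

In this section we use only $0<\beta<1$. The phase attached to $w$ is
$$\Theta^w_\chi(t)=\theta_\chi(t)+\operatorname{Im}(B_*+H_w)(\tfrac12+it,\chi)-Kw(\chi,t).$$
We wish to solve $w=\mathcal Tw$, where $\mathcal Tw(\chi,t)=W(\Theta_\chi^w(t))$.

Let $\mathcal C$ be the set of real $w\in L^\infty(\mathcal X\times\mathbb R)$ such that
$$|w|\le\frac\pi2,\qquad|\partial_tKw(\chi,t)|\le\ell_\chi(t)^{(1+\beta)/2}\quad\text{for all }\chi,t.$$
For fixed $\chi,t$, the quantities $Kw$, $\partial_tKw$ and $H_w(\frac12+it,\chi)$ are integrals of $w$ against $L^1$ kernels. So $\mathcal C$ is convex, and compact and metrizable for the weak-$*$ topology. It contains 0.

For $w\in\mathcal C$, (2) and (13) give
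$$(\Theta_\chi^w)'=\tfrac d2\ell_\chi+O\big(\ell_\chi^{(1+\beta)/2}\big)>0 .\tag{14}$$
If $w_n\to w$ in $\mathcal C$, the phases converge pointwise. By (14), $\Theta_\chi^w$ meets the discontinuities of $W$ only on a discrete set. So $\mathcal Tw_n\to\mathcal Tw$ almost everywhere, and hence weak-$*$. Thus $\mathcal T$ is continuous.

It remains to show that $\mathcal T$ preserves $\mathcal C$. Fix $w\in\mathcal C$, $\chi$ and $t_0$, drop $\chi$ from the notation, and put
$$l=\ell(t_0)\ge L,\qquad\epsilon=l^{(\beta-1)/2}.$$

We first freeze the kernel. Let $K_0$ be convolution with $l\,k(l\,\cdot)$. For any $w_1$ bounded by $\pi/2$,
$$(Kw_1-K_0w_1)'(t)\ll1\qquad(|t-t_0|\le1).\tag{15}$$
Indeed, with $v=t-\tau$ we have $|\ell(\tau)-l|\le(1+|v|)/2$. When $1+|v|\le l$, the mean value theorem gives
$$\ell(\tau)^2k'(\ell(\tau)v)-l^2k'(lv)\ll(1+|v|)\,l\,(1+l|v|)^{-4}.$$
For larger $|v|$, both terms are $O(v^{-2})$. Integration in $\tau$ gives (15).

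Next we rescale. Put
$$f(x)=K_0w(t_0)-K_0w(t_0+x/l).$$
This function is bounded, as are its derivatives, and its spectrum lies in $[-2\nu',2\nu']$. For $|x|\le l$ put
$$u(x)=\Theta^w(t_0+x/l)-\Theta^w(t_0)-\tfrac d2x,$$
and extend $u$ continuously by constants. On $|x|\le l$, the definition of $\mathcal C$ and (15) give $f'\ll\epsilon$, while (2), (13) and (15) give $u'-f'\ll\epsilon^2$. Since $f$ is bounded and $\epsilon^2l\ge1$, we have on the whole line
$$u'(x)\ll\epsilon,\qquad u(x)-f(x)\ll\epsilon^2|x|.\tag{16}$$

The function $w^\flat(x)=W\big(\Theta^w(t_0)+\frac d2x+u(x)\big)$ equals $\mathcal Tw(t_0+x/l)$ for $|x|\le l$. It jumps by $\pi$ at the points $x_m$ defined by
$$\Theta^w(t_0)+\tfrac d2x_m+u(x_m)=\pi(m+\tfrac12),$$
and its derivative elsewhere is $-\frac d2-u'$. By (15) and an integration by parts,
$$(K\mathcal Tw)'(t_0)=-l\int k'w^\flat+O(1)=l\Big(\pi\sum_mk(x_m)-\frac d2\int k+\int k'u\Big)+O(1).\tag{17}$$

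Let $x_m^0$ be defined like $x_m$, with 0 in place of $u$. These points form an arithmetic progression of step $2\pi/d$. By (16), $x_m-x_m^0\ll\epsilon|x_m^0|$, and then
$$x_m-x_m^0=-\tfrac2du(x_m)=-\tfrac2df(x_m^0)+O(\epsilon^2|x_m^0|).$$
Taylor's formula and the rapid decay of $k'$ and $k''$ give
$$\pi\sum_mk(x_m)=\pi\sum_mk(x^0_m)-\frac{2\pi}d\sum_m(k'f)(x_m^0)+O(\epsilon^2).$$
The Schwartz functions $k$ and $k'f$ have spectrum in $[-4\nu',4\nu']$, and $4\nu'<d$. So only the zero frequency survives in Poisson's formula, and the right side equals
$$\frac d2\int k-\int k'f+O(\epsilon^2).$$
By (16) we also have $\int k'u=\int k'f+O(\epsilon^2)$. The terms of order 1 and of order $\epsilon$ in (17) therefore cancel, which leaves
$$(K\mathcal Tw)'(t_0)\ll l\epsilon^2=l^\beta .$$
The constant is independent of $L$. So for large $L$ the left side is at most $l^{(1+\beta)/2}$ in absolute value, and $\mathcal Tw\in\mathcal C$. The Schauder–Tychonoff fixed point theorem now gives:

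**Theorem 2.** *For every sufficiently large $L$ there is $w\in\mathcal C$ such that $w(\chi,\cdot)=W(\Theta_\chi^w)$ for all $\chi\in\mathcal X$. The phases satisfy (14).*

## 5. The functions $\Lambda(s,\chi)$ and their zeros

Take this $w$, write $\Theta_\chi=\Theta_\chi^w$, and put
$$F(s)=\exp\big(B_*(s)+B_w(s)\big)=\sum_na_nn^{-s}.$$
This series converges absolutely for $\sigma>\frac12+\frac g{2\nu}$. By (5), its first $N$ coefficients are $1,a_2,\dots,a_N$ once $e^L>N$. Its twists are $F(s,\chi)=\exp\big((B_*+B_w)(s,\chi)\big)$.

The function $\Xi(s)=G_\chi(s)F(s,\chi)$ is holomorphic and has no zero for $\sigma>\frac12$. Define $t_m$ by $\Theta_\chi(t_m)=\pi(m+\frac12)$.

By Sections 2 and 3, $\operatorname{Im}\log\Xi$ is the Poisson integral of $w(\chi,\cdot)$ plus a function continuous on $\sigma\ge\frac12$ with boundary values $\Theta_\chi$. So it is bounded near each point of the critical line, and its boundary values are
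$$\Theta_\chi(t)+W(\Theta_\chi(t))=\pi m\qquad(t_{m-1}<t<t_m).$$
By Schwarz reflection, $\log\Xi$ extends holomorphically across each of these intervals, and $\Xi$ is real and nonzero there.

Near $\rho=\frac12+it_m$, consider the harmonic function
$$\operatorname{Im}\log\frac{\Xi(s)}{s-\rho}-\pi(m+\tfrac12).$$
It is bounded, and its boundary values vanish on both sides of $\rho$. Its odd reflection is a bounded harmonic function on a punctured disc, so the singularity is removable. Thus $\Xi(s)/(s-\rho)$ extends holomorphically, without zeros, to a neighbourhood of $\rho$.

Consequently $\Xi$ extends to an entire function with $\Xi(s)=\overline{\Xi(1-\bar s)}$. Its zeros are the points $\frac12+it_m$, and they are simple. The function $F(s,\chi)=\Xi(s)/G_\chi(s)$ is entire as well.

We check the order. By (6), the bound for $H_w$, Stirling's formula and the symmetry,
$$\log|\Xi(s)|\le C(1+|s|)\log(2+|s|)+C\log\Big(2+\frac1{|\sigma-1/2|}\Big),$$
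where $C$ may depend on $Q$ and $\chi$. The last term has bounded averages over unit discs, and $\log|\Xi|$ is subharmonic. So $\Xi$ and $F(s,\chi)$ have order at most 1.

For the Ramanujan bound we use Bohr's device of treating the $p^{-s}$ as independent variables. Fix $\varepsilon>0$ and an integer $n$ with $r$ distinct prime factors. In $B_*+B_w$, replace $p^{-s}$ by a variable $z_p$ if $p\mid n$, and by 0 otherwise. By (5) the result is a polynomial $\mathcal B(z)$, and $a_n$ is the coefficient of $\prod z_p^{v_p(n)}$ in $e^{\mathcal B}$.

Suppose $|z_p|=p^{-\varepsilon}$. In (4), the factor $P_y$ becomes
$$\frac1y\sum_{p\mid n}\phi\Big(\frac{\log p}y\Big)\frac{z_p\log p}{\sqrt p}\,\bar\chi'(p)\,p^{i\tau}.$$
By (8), the integral of its squared modulus over $[y]$ is $O(rye^{-2\varepsilon y})$. The factor $R_y$ becomes $O\big(\sum_{p\le e^{2h}}p^{-1/2}\big)=O(e^h)$. Hence
$$\mathcal B(z)\ll1+r\int_L^\infty y\,e^{y^{9/10}-2\varepsilon y}\,dy\ll_\varepsilon1+r .$$
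Cauchy's inequality gives $|a_n|\le n^\varepsilon e^{O_\varepsilon(1+r)}$. Since $r=o(\log n)$, we obtain $a_n\ll_\varepsilon n^{2\varepsilon}$.

Finally, suppose that $F$ were almost Eulerian, with exceptional set $S$. Then $\log F$ would be supported on prime powers and on integers composed of primes in $S$. Only finitely many integers of the form (5) are of this kind. So $\log F$ would be a Dirichlet polynomial, and $F$ would have no zeros. But $F$ vanishes at every $\frac12+it_m$.

We have proved:

**Theorem 3.** *Let $\gamma$ be a gamma factor of real degree $d>4$, let $|\omega|=1$, and let $a_2,\dots,a_N\in\mathbb C$. For every sufficiently large $Q$ there is an entire function $F\in\mathcal S^\sharp$, whose Dirichlet series begins with $1+a_22^{-s}+\dots+a_NN^{-s}$, such that:*

1. *$F$ satisfies (1), and $a_n\ll_\varepsilon n^\varepsilon$ for every $\varepsilon>0$;*
2. *all zeros of $\Lambda$ are simple and lie on the critical line;*
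3. *$F$ is not almost Eulerian.*

*Let moreover $d>8$, and prescribe gamma factors $\gamma_\pm$ of degree $d$, with $\gamma_+=\gamma$, and a unimodular $\omega_\chi$ for each primitive character, with $\omega_1=\omega$. Then, using the zero-free half-plane of [18], one can choose $F$ so that for every primitive $\chi$ modulo $q$ the twist $F(s,\chi)$ is entire of finite order,*
$$\Lambda(s,\chi)=(Qq^{d/2})^s\gamma_{\chi(-1)}(s)F(s,\chi)=\omega_\chi\,\overline{\Lambda(1-\bar s,\chi)},$$
*and all zeros of $\Lambda(s,\chi)$ are simple and lie on the critical line.*

## 6. Complements

By (14), consecutive zeros satisfy
$$t_{m+1}-t_m=\frac{2\pi}{d\,\ell_\chi(t_m)}\Big(1+O\big(\ell_\chi(t_m)^{-1/10}\big)\Big).$$
The normalized gaps thus tend to 1, in sharp contrast with the random matrix statistics expected of automorphic $L$-functions.

Our coefficients are small on average, and $a_p=0$ for all primes $p>N$. Nevertheless the failure of multiplicativity is felt to the right of the critical line. Suppose $F=Ee^C$, where $E$ is an Euler product and the Dirichlet series $C$ converges absolutely for $\sigma>\sigma_0$. Since $B_w$ carries no prime power, it converges absolutely in the same half-plane, and so does $F$. But the abscissa of absolute convergence of an element of $\mathcal S^\sharp$ of degree $d\ge1$ is at least $\frac12+\frac1{2d}$ ([14]; see [16, §2]). Hence $\sigma_0\ge\frac12+\frac1{2d}$.

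The triple product in (4) served two purposes: it prevented an Euler product, and it compensated for our ignorance of the zeros of Dirichlet $L$-functions. A proof of the Riemann hypothesis for these $L$-functions has been announced by Alpöge and Claude and formalized in Lean; see Banks's account [1]. With that input, a single prime suffices.

Take $B_*=0$ and $D_y=S_y^{\phi*\phi}$, whose continuous model is again $\Phi(yz)^2$. Choose $\eta<\frac12$ and $\beta<1$, both positive, with $2\nu\eta\beta>g$. In (10), move the whole contour to $\operatorname{Re}u=-\eta$, where $L'/L\ll\log\big(qq'(2+|v|+|u|)\big)$. The higher prime powers contribute $O(e^{-2\nu\eta y})$. Combining the result with the trivial bound, we get on $[y]$, for $j=0,1$,
$$E_y^{(j)}(iv)\ll y\min\big(1,(\ell+y)e^{-2\nu\eta y}\big)\ll y^2\ell^\beta e^{-2\nu\eta\beta y}.$$
Since $[y]$ has mass $O(e^{gy})$, Theorem 1 holds with this $\beta$. Theorem 2 follows as before, and so do the continuation, functional equation and location of zeros in Section 5.

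Now $B_w$ is supported on primes exceeding $e^L$, and (4) gives $b_p\ll p^{g/(2\nu)-1/2}$. So $|b_p|\le1$ for large $L$, and $F=\prod_p\exp(b_pp^{-s})$ has $|a_n|\le1$. Therefore:

**Theorem 4.** *Granted the Riemann hypothesis for $\zeta$, equation (1) has, for every gamma factor of real degree $d>4$, every $\omega$ and every large $Q$, a solution in the Selberg class whose nontrivial zeros are all simple and on the critical line. Granted it for all Dirichlet $L$-functions, for $d>8$ this solution can be chosen with twists as in Theorem 3.*

So the same functional equation has solutions satisfying the Riemann hypothesis both with and without an Euler product. Since $d$ need not be an integer, the Riemann hypothesis does not force the integrality of the degree conjectured in [6] either. A related integrality question, for Booker's $L$-data, is discussed in [2].

The restriction $d>4$ comes from two requirements: $\nu>1$ in the mean value (8), and $4\nu'<d$ in Poisson's formula. We do not know whether the Riemann hypothesis forces an Euler product in the remaining degrees $2\le d\le4$. Degree 2, which contains Hecke's modular forms for groups of infinite covolume, seems the most interesting case.

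## References

[1] W. D. Banks, *The Alpöge–Claude proof of the Riemann hypothesis*, arXiv:2612.09198.

[2] A. R. Booker, *L-functions as distributions*, Math. Ann. 363 (2015), 423–454.

[3] A. R. Booker, F. Thorne, *Zeros of L-functions outside the critical strip*, Algebra Number Theory 8 (2014), 2027–2042.

[4] L. de Branges, *Self-reciprocal functions*, J. Math. Anal. Appl. 9 (1964), 433–457.

[5] J.-F. Burnol, *Sur les « espaces de Sonine » associés par de Branges à la transformation de Fourier*, C. R. Math. Acad. Sci. Paris 335 (2002), 689–692.

[6] J. B. Conrey, A. Ghosh, *On the Selberg class of Dirichlet series: small degrees*, Duke Math. J. 72 (1993), 673–693.

[7] H. Davenport, H. Heilbronn, *On the zeros of certain Dirichlet series I, II*, J. London Math. Soc. 11 (1936), 181–185, 307–312.

[8] H. G. Diamond, H. L. Montgomery, U. M. A. Vorhauer, *Beurling primes with large oscillation*, Math. Ann. 334 (2006), 1–36.

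[9] P. X. Gallagher, *A large sieve density estimate near σ = 1*, Invent. Math. 11 (1970), 329–339.

[10] A. Granville, A. J. Harper, K. Soundararajan, *A new proof of Halász's theorem, and its consequences*, Compos. Math. 155 (2019), 126–163.

[11] H. Iwaniec, E. Kowalski, *Analytic Number Theory*, Amer. Math. Soc., 2004.

[12] J. Kaczorowski, M. Kulas, *On the non-trivial zeros off the critical line for L-functions from the extended Selberg class*, Monatsh. Math. 150 (2007), 217–232.

[13] J. Kaczorowski, A. Perelli, *On the structure of the Selberg class, I: 0 ≤ d ≤ 1*, Acta Math. 182 (1999), 207–241.

[14] J. Kaczorowski, A. Perelli, *On the structure of the Selberg class, VI: non-linear twists*, Acta Arith. 116 (2005), 315–341.

[15] J. Kaczorowski, A. Perelli, *On the structure of the Selberg class, VII: 1 < d < 2*, Ann. of Math. 173 (2011), 1397–1441.

[16] J. Kaczorowski, A. Perelli, *Some remarks on the convergence of the Dirichlet series of L-functions and related questions*, arXiv:1506.07630.

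[17] T. Nakamura, *L-functions with Riemann's functional equation and the Riemann hypothesis*, Q. J. Math. 74 (2023).

[18] OpenAI, *The Quasi-Riemann Hypothesis: A Zero-Free Half-Plane Re s > 7/8*, preprint, 30 September 2026, github.com/openai/math.

[19] M. Righetti, *Zeros of combinations of Euler products for σ > 1*, Monatsh. Math. 180 (2016), 337–356.

[20] E. Saias, A. Weingartner, *Zeros of Dirichlet series with periodic coefficients*, Acta Arith. 140 (2009), 335–344.

[21] A. Selberg, *Old and new conjectures and results about a class of Dirichlet series*, Proc. Amalfi Conf. on Analytic Number Theory, Univ. Salerno, 1992, 367–385.

[22] K. Seip, *Universality and distribution of zeros and poles of some zeta functions*, J. Anal. Math. 141 (2020), 331–381.
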